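\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\ME}{\mathcal{ME}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the generalized Hartree equation]{Finite time blow-up for the focusing generalized Hartree equation without symmetry or decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $H^1$ solutions of
$$iu_t+\Delta u+(|x|^{-(N-\gamma)}\ast|u|^p)|u|^{p-2}u=0,\quad x\in\R^N,$$
in the intercritical regime $0<s_c<1$, below the mass-energy threshold and above the gradient threshold. Without radial symmetry or finite variance, such solutions were only known to be unbounded in $H^1$. We prove that they blow up in finite time, with a lifespan bound of order $M[u]^{1/s_c}$. The result holds outside an explicit exceptional set of parameters, which involves finitely many powers $p$ in each dimension and never $p=2$. For exceptional parameters we show that a global solution would have to grow faster than every power of time. The same argument proves the strong conjecture of Holmer and Roudenko for the nonlinear Schr\"odinger equation in the whole range $0<s_c<1$; it was known for $s_c\le 1/2$. The main tool is a bounded virial weight, built from the solution by a matrix differential equation in the scale variable.
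\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the focusing generalized Hartree equation
\begin{equation}\label{gH}
iu_t+\Delta u+\big(|x|^{-(N-\gamma)}\ast|u|^p\big)|u|^{p-2}u=0,\qquad x\in\R^N,
\end{equation}
with $N\ge1$, $0<\gamma<N$ and $p\ge2$. For $p=2$ it is the Hartree equation of many-body quantum mechanics. The flow conserves the mass and the energy
$$
M[u]=\|u\|_{L^2}^2,\qquad E[u]=\tfrac12\|\nabla u\|_{L^2}^2-\tfrac1{2p}Z(u),\qquad
Z(u)=\iint\frac{|u(x)|^p|u(y)|^p}{|x-y|^{N-\gamma}}\,dx\,dy .
$$
The rescaling $u\mapsto\mu^{\frac{\gamma+2}{2(p-1)}}u(\mu x,\mu^2t)$ maps solutions to solutions and preserves the $\dot H^{s_c}$ norm, where
$$
s_c=\frac N2-\frac{\gamma+2}{2(p-1)} .
$$
We always assume $0<s_c<1$. Data $u_0\in H^1(\R^N)$ then generate a unique solution on a maximal interval $(T_*,T^*)$, and $\|\nabla u(t)\|_{L^2}\to\infty$ at a finite endpoint.

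Let $Q$ be a ground state, that is, a solution of $-Q+\Delta Q+(|x|^{-(N-\gamma)}\ast|Q|^p)|Q|^{p-2}Q=0$ that optimizes the Gagliardo--Nirenberg inequality for $Z$; see \cite[Section 4]{AR}. With $\theta=\frac{1-s_c}{s_c}$, define the scale invariant quantities
\begin{equation}\label{MEG}
\ME[u]=\frac{M[u]^\theta E[u]}{M[Q]^\theta E[Q]},\qquad
\mathcal G[u(t)]=\frac{\|u\|_{L^2}^\theta\|\nabla u(t)\|_{L^2}}{\|Q\|_{L^2}^\theta\|\nabla Q\|_{L^2}} .
\end{equation}
They do not depend on the choice of $Q$.

Arora and Roudenko \cite{AR} classified the solutions with $\ME[u_0]<1$. If $\mathcal G[u_0]<1$, the solution is global and scatters. If $\mathcal G[u_0]>1$, it blows up in finite time provided that $u_0$ is radial or has finite variance. For general data with $\mathcal G[u_0]>1$, their theorem leaves two possibilities: finite time blow-up, or $\|\nabla u(t_n)\|_{L^2}\to\infty$ along a sequence $|t_n|\to\infty$. This alternative had been obtained for the five-dimensional Hartree equation by Cao and Guo \cite{CG}. It can be resolved when the nonlinearity carries a coefficient that decays in space \cite{BS}, but we know of no such result for \eqref{gH}.

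The question has a longer history for the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
iu_t+\Delta u+|u|^{q-2}u=0,\qquad s_c=\frac N2-\frac2{q-2}.
\end{equation}
Blow-up for finite variance goes back to Glassey \cite{Gl}, and for radial data to Ogawa and Tsutsumi \cite{OT}. For general data, Holmer and Roudenko \cite{HR} proved the above alternative for the 3d cubic equation; see \cite{AN,Gu,DWZ} for other powers. Their \emph{strong conjecture} states that the blow-up always occurs in finite time. Very recently Yang \cite{Y} proved it for the 3d cubic equation, and Liu and Yang \cite{LY} extended his method to $N\ge2$ and $0<s_c\le\frac12$. The estimate on which that method rests fails for $s_c>\frac12$, see \cite[Remark 3.3]{LY}.

We call the parameters of \eqref{gH} \emph{exceptional} if
\begin{equation}\label{exc}
p=2+\frac2n\ \text{ for an integer }1\le n\le N-2,\qquad\text{or}\qquad p=2+\frac2{N-1}\ \text{ and }\ \gamma=N-1 .
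\end{equation}
Our main result removes the second possibility in the theorem of \cite{AR} for all other parameters.

\begin{theorem}\label{main}
Let $0<s_c<1$ and suppose that $(p,\gamma)$ is not exceptional. If $u_0\in H^1(\R^N)$ satisfies $\ME[u_0]<1$ and $\mathcal G[u_0]>1$, then the solution of \eqref{gH} blows up in finite time in both directions, and
\begin{equation}\label{life}
T^*-T_*\le C\,M[u_0]^{1/s_c},
\end{equation}
where $C$ depends only on $N$, $p$, $\gamma$ and $\max\{\ME[u_0],0\}$.
\end{theorem}

Combined with \cite{AR}, this says that every solution with $\ME<1$ either scatters in both directions or blows up in finite time in both directions. The theorem applies to every nonzero solution with $E\le0$. No assumption is made on the momentum, so the Galilean invariant version \cite[Theorem 1.2]{AR} is improved in the same way by boosting to zero momentum.

The classical case $p=2$ is never exceptional. For $N=1$ there are no exceptions, for $N=2$ the only one is $(p,\gamma)=(4,1)$, and for $N=3$ they are $p=4$ and $(p,\gamma)=(3,2)$. We expect Theorem \ref{main} to hold in these cases too, but we have not proved it. What we prove there is the following quantitative form of the alternative.

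\begin{theorem}\label{growth}
Let $0<s_c<1$ and let $(p,\gamma)$ be exceptional. If $\ME[u_0]<1$ and $\mathcal G[u_0]>1$, then either $T^*<\infty$, or
$$
\lim_{T\to\infty}T^{-n}\sup_{0\le t\le T}\|\nabla u(t)\|_{L^2}=\infty\qquad\text{for every }n .
$$
The same holds for negative times.
\end{theorem}

For the local nonlinearity there are no exceptions. In the next statement, \eqref{MEG} is formed with the energy $\frac12\|\nabla u\|_{L^2}^2-\frac1q\|u\|_{L^q}^q$ and the ground state of \eqref{NLS}.

\begin{theorem}\label{thmNLS}
Let $N\ge1$ and $0<s_c<1$. Every $H^1$ solution of \eqref{NLS} with $\ME[u_0]<1$ and $\mathcal G[u_0]>1$ blows up in finite time in both directions and satisfies \eqref{life}, with $C$ depending only on $N$, $q$ and $\max\{\ME[u_0],0\}$.
\end{theorem}

We take from Yang \cite{Y} the idea of a bounded virial weight that depends on the solution, together with the form of the bound \eqref{life}. His weight is built from the one-dimensional marginals of $|u|^2$, and it reproduces the full virial identity where they are large. If $s_c>\frac12$, or if the convolution kernel decays slowly, a solution can concentrate while all its marginals stay small. We therefore give up the full identity.

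For \eqref{NLS}, a concentration at scale $r$ carries mass at least of order $r^\beta$ with $\beta=2s_c$, and the virial argument survives the loss of fewer than $\beta$ directions. We construct a weight whose gradient is essentially at most the identity, and which loses at most $\lceil\beta\rceil-1$ directions at every such concentration. The weight is a superposition over scales of anisotropic two-particle weights, whose shape is steered by a matrix differential equation. Its time derivative is controlled by the positivity behind the interaction Morawetz estimate \cite{CKSTT}; averaging such estimates over scales appears in \cite{DM}. The count of directions was suggested by the dimension bounds for divergence free matrix measures in \cite{ADHR}, which we do not use. The construction needs $\beta\notin\mathbb Z$, and for $\beta=1$ we use Yang's weight. The remaining borderline cases give \eqref{exc}.

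Section \ref{pre} collects the virial identity and some inequalities. The weight is constructed in Section \ref{weight}, and Section \ref{pot} shows that the potential energy lives where the weight is effective. Theorems \ref{main}, \ref{growth} and \ref{thmNLS} are proved in Sections \ref{blow}, \ref{div} and \ref{secNLS}. The appendix treats $\beta=1$.

\section{Preliminaries}\label{pre}

\subsection{Notation}
By scaling we assume from now on that $M[u]=1$. Put
$$
b=N-\gamma,\qquad \alpha=2s_c,\qquad \kappa=(p-2)N+b=2+(p-1)\alpha .
$$
We write $\rho=|u|^2$, $j=\Im(\bar u\nabla u)$, $H=\|\nabla u\|_{L^2}^2$, $Z=Z(u)$, and
$$
m(x,r)=\int_{B(x,r)}\rho,\qquad d\Pi=\frac{|u(x)|^p|u(y)|^p}{|x-y|^b}\,dx\,dy,\qquad e=\frac{x-y}{|x-y|}.
$$
Thus $\Pi$ is a symmetric measure on $\R^{2N}$ of total mass $Z$. The time variable is usually suppressed. For a matrix, $|\cdot|$ is the operator norm. The virial functional is
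\begin{equation}\label{K}
K=2H-\tfrac\kappa pZ=2\kappa E-(\kappa-2)H .
\end{equation}

\subsection{Virial identity}
Solutions of \eqref{gH} belong to $C_tH^1$ and, locally in time, to $L^2_tW^{1,r_1}$ with $r_1=\frac{2Np}{N+\gamma}$, see \cite[Section 2]{AR}. They satisfy $\rho_t=-2\dv j$ in the sense of distributions.

\begin{lemma}\label{virial}
Let $a$ be a real vector field that is locally Lipschitz in $t$ with values in $W^{2,\infty}(\R^N)$. Then $\Phi=\int a\cdot j\,dx$ is locally absolutely continuous, and
$$
\Phi'=\int\partial_ta\cdot j+\frac12\int\nabla\dv a\cdot\nabla\rho+2\Re\sum_{i,l}\int\partial_ia_l\,\partial_i\bar u\,\partial_lu-\frac1p\int S\,d\Pi ,
$$
where
$$
S(x,y)=(p-2)\dv a(x)+b\,\frac{(a(x)-a(y))\cdot e}{|x-y|}.
$$
\end{lemma}

\begin{proof}
Let $F$ be the nonlinearity. Mollify the equation in $x$ and use
$$
\partial_tj=\tfrac12\nabla\Delta\rho-2\dv\Re(\nabla\bar u\otimes\nabla u)+\Re(\bar u\nabla F-\bar F\nabla u).
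$$
The last term contributes $-\Re\int\bar F(2a\cdot\nabla u+u\dv a)$. The mollifier can be removed because $F\in C_tL^{r_1'}$ and $u\in L^2_tW^{1,r_1}$. Now write $\Re(\bar F\nabla u)=\frac1p(|x|^{-b}\ast|u|^p)\nabla|u|^p$, integrate by parts and symmetrize in $x,y$.
\end{proof}

\begin{lemma}\label{trap}
Let $\ME[u_0]<1$ and $\mathcal G[u_0]>1$. Put $E_0=M[Q]^\theta E[Q]$ and $\delta_0=2\kappa E_0(1-\max\{\ME[u_0],0\})$. Then $E\le E_0$ and $K\le-\delta_0$ on $(T_*,T^*)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{AR}, $\mathcal G[u(t)]>1$ for all $t$. The Pohozaev identity says that $K$ vanishes at $Q$. Hence $(\kappa-2)H>(\kappa-2)M[Q]^\theta\|\nabla Q\|_{L^2}^2=2\kappa E_0$, and the claim follows from \eqref{K}.
\end{proof}

\subsection{Inequalities}
The centered maximal operator of any finite Borel measure on $\R^N$ is bounded on $L^2$ of that measure, with a constant depending only on $N$ \cite[Theorem 2.19]{Ma}. Apply this to $\rho\,dx$ and $|\nabla u|/|u|$. The function
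$$
\nu(x)=\sup_{r>0}\frac1{m(x,r)}\int_{B(x,r)}|u||\nabla u|
$$
then satisfies
\begin{equation}\label{max}
\int\nu\,|u||\nabla u|\lesssim H,\qquad \omega\ast(|u||\nabla u|)\le\nu\,(\omega\ast\rho),
\end{equation}
for every radial nonincreasing $\omega\ge0$. Note that $|j|\le|u||\nabla u|$ and $|\nabla\rho|\le2|u||\nabla u|$.

Let $U$ be the Hardy--Littlewood maximal function of $|\nabla u|$, so that $\|U\|_{L^2}^2\lesssim H$. As in Hedberg \cite{He}, we use that for almost every $x$ and all $r>0$,
\begin{equation}\label{hed}
|u(x)|\le CrU(x)+\frac1{|B(x,r)|}\int_{B(x,r)}|u| .
\end{equation}

\begin{lemma}\label{posdef}
For every bounded measurable $\xi:\R^N\to\R^N$,
$$
\int\xi(x)\cdot(I-b\,e\otimes e)\,\xi(y)\,d\Pi\ge0 .
$$
\end{lemma}

\begin{proof}
Since $|z|^{-b}=c\int_0^\infty e^{-s|z|^2}s^{b/2-1}ds$ with $c>0$,
$$
\Big(I-b\frac{z\otimes z}{|z|^2}\Big)|z|^{-b}=\nabla\big(z|z|^{-b}\big)=\frac c2\int_0^\infty\big(-\nabla^2e^{-s|z|^2}\big)s^{b/2-2}\,ds .
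$$
The integral of the absolute value is $O(|z|^{-b})$, and the Fourier transform of $-\nabla^2e^{-s|z|^2}$ is a nonnegative matrix.
\end{proof}

\section{An adapted virial weight}\label{weight}

This section uses only that $u\in C_tH^1$, $M[u]=1$ and $\rho_t=-2\dv j$.

\begin{proposition}\label{W}
Let $\beta\in(0,N)$ be a noninteger or equal to $1$, and let $k=\lceil\beta\rceil$. Given $\delta,m_0\in(0,1)$ and $L\ge1$, there is $C_0=C_0(N,\beta,\delta,m_0,L)\ge1$ with the following property. For all $0<\lambda\le m_0L^{-\beta}$ and $0<r_0<1$ there are a vector field $a$, as in Lemma \ref{virial}, and a continuous field $A$ of symmetric matrices such that:
\begin{enumerate}
\item[(i)] $|a|\le R:=C_0\lambda^{-1/\beta}$, $-\delta I\le A\le I$ and $|\nabla a-A|\le\delta$;
\item[(ii)] $\int\partial_ta\cdot j+\frac12\int\nabla\dv a\cdot\nabla\rho\le\delta H$ for almost every $t$;
\item[(iii)] if $r\ge r_0$ and $m(x,r)\ge\lambda r^\beta$, then $\tr(I-A(x))\le k-1+\delta$, and $|A(y)-A(x)|\le\delta$ for $|y-x|\le r$;
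\item[(iv)] if $m(x,L)\ge m_0$, then $|A(y)-I|\le\delta$ for $|y-x|\le L$.
\end{enumerate}
\end{proposition}

\begin{proof}
The case $\beta=1$ is in Appendix \ref{app}. Here $\beta\notin\mathbb Z$.

\medskip
\noindent\textit{Step 1. Construction.}
Put $\delta_1=\frac\delta{4N}$ and $y_*=\frac{k-\beta}{2k}\in(0,\frac12)$. Fix $h\in C^\infty(\R)$ with $h'>0$, with $h'=1$ outside a compact set, and with
\begin{equation}\label{h}
h(-N)\ge-\delta_1,\qquad h(0)=0,\qquad h(y_*)\ge1-\delta_1,\qquad h(1)\le1 .
\end{equation}
Let $g=h'\circ h^{-1}$. Since $g-1\in C_c^\infty$, the map $\cA\mapsto g(\cA)$ is smooth on symmetric matrices and has bounded derivatives. Its values $G$ satisfy $cI\le G\le CI$.

In this proof, implicit constants depend only on $N$, $\beta$ and $h$. We will choose $\eps>0$ small in terms of these, $\delta$ and $m_0$, and then $C_0$ large in terms of $\eps$.

For $cI\le G\le CI$ let
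$$
\Gamma_{r,G}(z)=r^{-\beta}\exp\Big(-\frac{Gz\cdot z}{2r^2}\Big),\qquad \omega_r(z)=r^{-\beta}\Big(1+\frac{|z|}r\Big)^{-\beta-1}.
$$
Then $|\partial_G^i\nabla^l\Gamma_{r,G}|\lesssim r^{-l}\omega_r$ for each $i,l$. Define
$$
\eta_0=r^{-\beta}m(x,r),\qquad \mu=\omega_r\ast\rho,\qquad J=R^{-\beta}+\int\frac{\rho(y)\,dy}{(r^2+\eps^2|x-y|^2)^{\beta/2}} .
$$
For each $(x,t)$ we solve, for $r_0\le r\le R$, the following system for a scalar $\tau$ and a symmetric matrix $\cA$:
\begin{equation}\label{ode}
-r\partial_r\tau=\eps\,\frac\eta J,\qquad -r\partial_r\cA=-Wr^2\,\nabla^2\Gamma_{r,G}\ast\rho,\qquad \tau|_{r=R}=0,\quad\cA|_{r=R}=0,
\end{equation}
where
$$
G=g(\cA),\qquad\eta=\Gamma_{r,G}\ast\rho,\qquad W=\frac{\eps e^{-\tau}}J .
$$
Convolutions are always computed with $G$ frozen, and are then evaluated at $x$ and $G=G(x,r)$. We set
\begin{equation}\label{adef}
a(x)=-\int_{r_0}^RWr^2\,\nabla\Gamma_{r,G}\ast\rho\ \frac{dr}r,\qquad A(x)=\cA(x,r_0).
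\end{equation}
We have $\tau\ge0$ and $J\ge R^{-\beta}$. The right-hand side of \eqref{ode} is smooth in $(x,\tau,\cA)$ and $C^1$ in $t$, with bounded derivatives. So the solution exists on $[r_0,R]$ and $a$ has the required regularity. Directly from the definitions,
\begin{equation}\label{basic}
\eta_0\lesssim\eta\lesssim\mu\lesssim J,\qquad W\mu\lesssim\eps,\qquad\partial_rW\ge0,\qquad\int_r^RW\eta\,\frac{ds}s=1-e^{-\tau(r)} .
\end{equation}

\medskip
\noindent\textit{Step 2. The coefficients vary slowly.}
Differentiating the kernel of $J$ and using \eqref{max}, we get $|\nabla^lJ|\lesssim(\eps/r)^lJ$ and $|\partial_tJ|\lesssim\eps\nu J/r$. Write \eqref{ode} as $-r\partial_r\Theta=\eps F(x,t,r,\Theta)$ with $\Theta=(\tau,\cA)$. Since $\mu\lesssim J$,
$$
|\partial_\Theta^i\nabla_x^lF|\lesssim r^{-l},\qquad|\partial_tF|\lesssim\nu(x)/r .
$$
Thus $X=\nabla\Theta$ satisfies $|r\partial_rX|\le C\eps(|X|+r^{-1})$ and vanishes at $r=R$. Gronwall's inequality gives
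$$
|X(r)|\le C\eps\int_r^R(s/r)^{C\eps}s^{-2}\,ds\lesssim\eps/r .
$$
The same argument gives $|\nabla^2\Theta|\lesssim\eps/r^2$ and $|\partial_t\Theta|\lesssim\eps\nu/r$. Hence, for $l=1,2$,
\begin{equation}\label{slow}
|\nabla^lG|+\frac{|\nabla^lW|}W\lesssim\frac\eps{r^l},\qquad|\partial_tG|+\frac{|\partial_tW|}W\lesssim\frac{\eps\nu}r,\qquad|\partial_rG|\lesssim\frac\eps r .
\end{equation}

Next, if $w\ge0$ is nondecreasing on $[r_1,r_2]$, then
\begin{equation}\label{comp}
\int_{r_1}^{r_2}w\mu\,\frac{dr}r\lesssim\int_{r_1}^{r_2}w\eta_0\,\frac{dr}r+\sup_{[r_1,r_2]}wJ .
\end{equation}
Indeed, $\mu(r)\lesssim\sum_{n\ge0}2^{-n}\eta_0(2^nr)$. Where $2^nr\le r_2$, use $w(r)\le w(2^nr)$ and change variables. The remaining $r$ form a set of logarithmic measure at most $n\log2$, on which $\eta_0(2^nr)\lesssim J(2^nr)\le J(r)$. This proves \eqref{comp}. Taking $w=W$ and using \eqref{basic}, we obtain
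\begin{equation}\label{tail}
\int_{r_0}^rW\mu\,\frac{ds}s\lesssim e^{-\tau(r)}\le1\qquad(r_0\le r\le R).
\end{equation}

Now differentiate \eqref{adef} in $x$. The term in which the derivative falls on the convolution is exactly $A$. By \eqref{slow} and \eqref{tail}, the other terms are $O(\eps)$. So
\begin{equation}\label{grad}
|\nabla a-A|\lesssim\eps,\qquad|a|\lesssim\int_{r_0}^RW\mu\,dr\lesssim\eps R .
\end{equation}

\medskip
\noindent\textit{Step 3. Eigenvalues.}
Let $Y=h^{-1}(\cA)$. We have
$$
-r^2\nabla^2\Gamma_{r,G}(z)=\Big(G-\frac{Gz\otimes Gz}{r^2}\Big)\Gamma_{r,G}(z),
$$
so that $-r\partial_r\cA\le W\eta\,g(\cA)$. The largest eigenvalue $\lambda_1$ of $\cA$ is Lipschitz in $r$. Testing with its eigenvector gives $-r\partial_r\lambda_1\le W\eta\,g(\lambda_1)$ almost everywhere. Since $(h^{-1})'=1/g$, it follows from \eqref{basic} that
\begin{equation}\label{Yup}
Y\le I .
\end{equation}
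For the trace we have
\begin{equation}\label{trY}
-r\partial_r\tr Y=\tr\big(G^{-1}(-r\partial_r\cA)\big)=W(N\eta-\zeta),\qquad\zeta=\Big(\frac{Gz\cdot z}{r^2}\,\Gamma_{r,G}\Big)\ast\rho .
\end{equation}
By \eqref{slow}, $\zeta=\beta\eta+r\partial_r\eta+O(\eps\mu)$. Since $W$ is nondecreasing in $r$, an integration by parts gives $\int_r^RW\partial_s\eta\,ds\le(W\eta)|_{s=R}\lesssim\eps$. Therefore
\begin{equation}\label{Ylow}
\tr Y(x,r)\ge(N-\beta)\big(1-e^{-\tau(x,r)}\big)-C\eps .
\end{equation}
For small $\eps$, \eqref{Yup} and \eqref{Ylow} give $-NI\le Y\le I$. By \eqref{h}, $-\delta_1I\le\cA\le I$. Together with \eqref{grad} this proves (i).

\medskip
\noindent\textit{Step 4. Points of concentration.}
Suppose that $r\ge r_0$ and $m(x,r)\ge\lambda r^\beta$. Then $r\le\lambda^{-1/\beta}\le R$ and $J(x,r)\ge2^{-\beta/2}\lambda$, whereas $J(x,R)\le2C_0^{-\beta}\lambda$. We also have $-r\partial_rJ\le C_\eps\mu$. By \eqref{comp} with $w=1/J$,
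$$
\log\frac{J(x,r)}{J(x,R)}\le C_\eps\int_r^R\frac\mu J\,\frac{ds}s\le C_\eps'\big(\tau(x,r)+1\big).
$$
We choose $C_0$ so large that this forces $e^{-\tau(x,r)}\le\eps$.

By Step 2, $\tau(\cdot,r)$ and $\cA(\cdot,r)$ vary by $O(\eps)$ on $B(x,r)$. By \eqref{ode} and \eqref{tail}, $|A(y)-\cA(y,r)|\lesssim e^{-\tau(y,r)}$. Hence
\begin{equation}\label{frozen}
|A(y)-\cA(x,r)|\lesssim\eps\qquad\text{for }|y-x|\le r .
\end{equation}
If $k$ eigenvalues of $Y(x,r)$ were smaller than $y_*$, then \eqref{Yup} would give
$$
\tr Y(x,r)\le N-k+ky_*=N-\beta-\tfrac12(k-\beta),
$$
which contradicts \eqref{Ylow} for small $\eps$. So at most $k-1$ eigenvalues of $\cA(x,r)$ are smaller than $1-\delta_1$, and $\tr(I-\cA(x,r))\le k-1+N\delta_1$. With \eqref{frozen} this proves (iii).

If $m(x,L)\ge m_0$, the above applies with $r=L$. For $s\ge L$ we have $s^\beta J(x,s)\gtrsim m_0$, and so
$$
\int_L^RW\zeta\,\frac{ds}s\lesssim\frac\eps{m_0}\int\rho(y)\int_0^\infty\frac{|x-y|^2}{s^2}e^{-c|x-y|^2/s^2}\,\frac{ds}s\,dy\lesssim\frac\eps{m_0}.
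$$
By \eqref{trY}, $\tr Y(x,L)\ge N-C\eps/m_0$. In view of \eqref{Yup}, all eigenvalues of $Y(x,L)$ exceed $y_*$ if $\eps$ is small. Now (iv) follows from \eqref{h} and \eqref{frozen}.

\medskip
\noindent\textit{Step 5. The time derivative.}
By \eqref{slow}, \eqref{tail} and the continuity equation,
$$
\partial_ta=2\int_{r_0}^RWr^2\,\nabla^2\Gamma_{r,G}\ast j\ \frac{dr}r+O(\eps\nu).
$$
By the convolution formula for Gaussians,
$$
-\nabla^2\Gamma_{r,G}(x-y)=\int\psi_G(x-z)\otimes\psi_G(y-z)\,dz,\qquad\psi_G(z)=c_N\frac{(\det G)^{1/4}}{r^{(N+\beta)/2}}\,\nabla e^{-Gz\cdot z/r^2}.
$$
Fix $r$. By \eqref{slow}, $|G(z)-G(x)|\lesssim\eps|x-z|/r$ and $|W(z)-W(x)|\lesssim\eps W(x)e^{C|x-z|/r}$. Replacing $W(x)$ and $G(x)$ by $W(z)$ and $G(z)$ under the integral, we get
$$
-W(x)\nabla^2\Gamma_{r,G(x)}(x-y)=\int W(z)\,\psi_{G(z)}(x-z)\otimes\psi_{G(z)}(y-z)\,dz+O\big(\eps r^{-2}W(x)\omega_r(x-y)\big).
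$$
Paired with $j(x)\otimes j(y)$, the first kernel on the right gives
$$
\int W(z)\Big(\int\psi_{G(z)}(x-z)\cdot j(x)\,dx\Big)^2dz\ge0 .
$$
Thus, by \eqref{max} and \eqref{tail},
\begin{equation}\label{at}
\int\partial_ta\cdot j\le C\eps\int\nu|j|\le C\eps H .
\end{equation}

\medskip
\noindent\textit{Step 6. Second derivatives.}
Differentiate \eqref{adef} twice, once as it stands and once with $\nabla\Gamma_{r,G}\ast\rho$ written as $\Gamma_{r,G}\ast\nabla\rho$. By \eqref{slow} and \eqref{max},
$$
|\nabla^2a|\lesssim\int_{r_0}^RW\mu\,\min\{r^{-1},\nu\}\,\frac{dr}r .
$$
Since $W\mu\lesssim\eps$, the scales $r\ge1/\nu$ contribute $O(\eps\nu)$. Let $r_1=\min\{1/\nu,R\}$, and assume $r_1>r_0$, as otherwise there are no other scales. We have
$$
\partial_r\big(r^{-N}m(x,r)\big)=r^{-N-1}\int_{B(x,r)}(y-x)\cdot\nabla\rho\,dy\ge-2\nu\,r^{-N}m(x,r).
$$
Hence $\eta_0(r)\le e^2(r/r_1)^{N-\beta}\eta_0(r_1)$ for $r\le r_1$. As $\beta<N$ and $W(r)\le W(r_1)$, \eqref{comp} gives $\int_{r_0}^{r_1}W\mu\,\frac{dr}r\lesssim\eps$. Therefore $|\nabla^2a|\lesssim\eps\nu$, and $\int|\nabla\dv a||\nabla\rho|\lesssim\eps H$ by \eqref{max}. With \eqref{at} this proves (ii).
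\end{proof}

\section{Localization of the potential energy}\label{pot}

Fix $\beta\in(0,N)$ and $\lambda\in(0,1)$, and put
$$
\ell(x)=\sup\big(\{0\}\cup\{r>0:m(x,r)\ge\lambda r^\beta\}\big),\qquad\Omega=\{\ell=0\},\qquad q_\beta=2+\frac4{N-\beta}.
$$
The supremum is attained, and $m(x,r)<\lambda r^\beta$ for $r>\ell(x)$. Constants in this section do not depend on $\lambda$.

\begin{lemma}\label{long}
We have
\begin{equation}\label{morrey}
\int_\Omega|u|^{q_\beta}\lesssim\lambda^{\frac2{N-\beta}}H .
\end{equation}
For any $p$ and $b$ with $2\le2p-2\le q_\beta$ and $0<b<\beta$,
\begin{equation}\label{Zlong}
Z(u\mathbf 1_\Omega)\lesssim\lambda^{b/\beta}(1+H).
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\Omega$, the average in \eqref{hed} is at most $C\lambda^{1/2}r^{-(N-\beta)/2}$. Choose $r$ so that this bound equals $|u(x)|/2$. We get $|u(x)|^{q_\beta}\lesssim\lambda^{2/(N-\beta)}U(x)^2$, which gives \eqref{morrey}.

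Also, for $x\in\Omega$,
$$
(|\cdot|^{-b}\ast\rho)(x)\lesssim\sum_{r\in2^{\mathbb Z}}r^{-b}\min\{\lambda r^\beta,1\}\lesssim\lambda^{b/\beta}.
$$
If $|u(y)|\le|u(x)|$, then $|u(x)|^p|u(y)|^p\le|u(x)|^{2p-2}\rho(y)$. By symmetry, $Z(u\mathbf 1_\Omega)\lesssim\lambda^{b/\beta}\int_\Omega|u|^{2p-2}$. Finally, $|u|^{2p-2}\le|u|^2+|u|^{q_\beta}$.
\end{proof}

\begin{lemma}\label{short}
If $b>\alpha$ and $\beta=\alpha$, then
$$
\Pi\big(|x-y|>\max\{\ell(x),\ell(y)\}\big)\lesssim\lambda^{\frac\gamma{N-\alpha}}(H+Z).
$$
\end{lemma}

\begin{proof}
By symmetry we may restrict to $|u(y)|\le|u(x)|$. For fixed $x$, the integral of $|x-y|^{-b}|u(y)|^p$ over such $y$ with $|x-y|>\ell(x)$ is at most a constant times
$$
\sum_{r\in2^{\mathbb Z}}r^{-b}\min\big\{|u(x)|^pr^N,\ |u(x)|^{p-2}\lambda r^\alpha\big\}\lesssim|u(x)|^p\Big(\frac\lambda{|u(x)|^2}\Big)^{\frac\gamma{N-\alpha}},
$$
since $\alpha<b<N$. As $2p-\frac{2\gamma}{N-\alpha}=q_\alpha$, it remains to show that $\int|u|^{q_\alpha}\lesssim H+Z$.

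Use \eqref{hed} with $r=|u(x)|^{-2/(N-\alpha)}$. If the first term is at least $|u(x)|/2$, then $|u(x)|^{q_\alpha}\lesssim U(x)^2$. Otherwise the average is at least $|u(x)|/2$, and Jensen's inequality gives
$$
|u(x)|^p\,(|\cdot|^{-b}\ast|u|^p)(x)\gtrsim r^\gamma|u(x)|^{2p}=|u(x)|^{q_\alpha}.
$$
Integrating in $x$ finishes the proof.
\end{proof}

\begin{lemma}\label{bdd}
Given $H_1,\delta>0$, there are $L\ge1$ and $m_0\in(0,1)$ such that $H\le H_1$ implies
$$
\Pi\big(|x-y|>L\ \text{ or }\ m(x,L)<m_0\big)\le\delta .
$$
\end{lemma}

\begin{proof}
Let $2^*=\frac{2N}{N-2}$, with $2^*=\infty$ if $N\le2$. Since $2\le p<2^*$, we have $\Pi(|x-y|>L)\le L^{-b}\|u\|_{L^p}^{2p}\le\delta/2$ for large $L$.

Let $\Omega'=\{m(\cdot,L)<m_0\}$ and $2<s<2^*$. Cover $\Omega'$ by disjoint congruent cubes $\Box$ of diameter $1$ that meet it. Each has mass at most $m_0$. By the Gagliardo--Nirenberg and Sobolev inequalities on cubes,
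\begin{equation}\label{cubes}
\int_{\Omega'}|u|^s\lesssim\sup_\Box\|u\|_{L^s(\Box)}^{s-2}\sum_\Box\|u\|_{H^1(\Box)}^2\le C(H_1)\,m_0^{c}
\end{equation}
for some $c>0$. Take $s=\frac{2Np}{N+\gamma}$, which lies in $(2,2^*)$. The Hardy--Littlewood--Sobolev inequality gives $\Pi(x\in\Omega')\lesssim\|u\|_{L^s(\Omega')}^p\|u\|_{L^s}^p$, which is at most $\delta/2$ for small $m_0$.
\end{proof}

\section{Blow-up in finite time}\label{blow}

Theorem \ref{main} follows from Lemma \ref{trap}, scaling, and the next criterion, which does not involve the ground state.

\begin{proposition}\label{crit}
Suppose that $(p,\gamma)$ is not exceptional, and let $E_0,\delta_0>0$. If a solution of \eqref{gH} satisfies $M=1$, $E\le E_0$ and $K\le-\delta_0$ on a time interval $\mathcal I$, then $|\mathcal I|\le C(N,p,\gamma,E_0,\delta_0)$.
\end{proposition}

\begin{proof}
Constants may now depend on $N,p,\gamma,E_0,\delta_0$, but not on the parameters $\delta,L,m_0,\lambda,r_0$ of Proposition \ref{W}. The assumption on $K$ gives
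\begin{equation}\label{HZ}
1+H\lesssim Z\qquad\text{on }\mathcal I .
\end{equation}

\medskip
\noindent\textit{Step 1. Choice of $\beta$.}
As before, $k=\lceil\beta\rceil$. In the \emph{short range case} $b>\alpha$, take $\beta=\alpha\in(0,2)$, and put
$$
\kappa'=\kappa-(p-1)(k-1)=2+(p-1)(\alpha-k+1)>2 .
$$
In the \emph{long range case} $b\le\alpha$ we have $p>2$, because $p=2$ gives $b=2+\alpha$. Put
$$
\beta_*=N-\frac2{p-2},\qquad\text{so that}\qquad(p-2)(\beta_*-\alpha)=\alpha-b .
$$
Then $b\le\alpha\le\beta_*<N$. Condition \eqref{exc} says that $\beta_*$ is an integer $\ge2$ or that $\beta_*=b=1$. So either $\beta_*\notin\mathbb Z$, and we take any $\beta\in(\beta_*,\lceil\beta_*\rceil)$, or $b<\beta_*=1$, and we take $\beta=1$. In both situations $b<\beta$, $2p-2\le q_\beta$ and $k-1<\beta_*$. We put
$$
\kappa'=(p-2)(N-k+1)>2 .
$$

\medskip
\noindent\textit{Step 2. The potential term.}
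Let $a$ and $A$ be given by Proposition \ref{W}, and let $\Phi=\int a\cdot j$. By Lemma \ref{virial} and properties (i) and (ii),
\begin{equation}\label{Phi1}
|\Phi|\le RH^{1/2},\qquad\Phi'\le(2+3\delta)H-\frac1p\int S\,d\Pi,\qquad|S|\lesssim1 .
\end{equation}
Set $\mathcal E=\Pi(|x-y|<r_0)+\Pi(0<\ell(x)<r_0)$. Then $0\le\mathcal E\le2Z$, and $\mathcal E\to0$ as $r_0\to0$ at each time. We claim that, for some $c>0$,
\begin{equation}\label{Slow}
\int S\,d\Pi\ge\big(\kappa'-C\sqrt\delta-C\lambda^c\big)Z-C\mathcal E .
\end{equation}

Consider first the long range case. By (i), the second term of $S$ is at least $-2b\delta$ everywhere. By (iii), $\dv a(x)\ge N-k+1-C\delta$ if $\ell(x)\ge r_0$. So $S\ge\kappa'-C\delta$ for such $x$. The kernel $|x|^{-b}$ is positive definite, hence
\begin{equation}\label{CS}
\Pi(x\in\Omega)\le Z(u\mathbf 1_\Omega)^{1/2}Z^{1/2}.
\end{equation}
Now \eqref{Slow} follows from \eqref{Zlong} and \eqref{HZ}.

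In the short range case, call $(x,y)$ good if $\max\{\ell(x),\ell(y)\}\ge\max\{|x-y|,r_0\}$. By Lemma \ref{short}, the other pairs have measure at most $C\lambda^cZ+\mathcal E$. Let $B=I-A\ge0$. For a good pair, (i) and (iii) show that $\tr B(x)\le k-1+C\delta$, that $B(y)=B(x)+O(\delta)$, and that $\nabla a=I-B(x)+O(\delta)$ on the segment from $x$ to $y$. Since the matrix square root is H\"older continuous with exponent $\frac12$,
\begin{align*}
S&=(p-2)(N-\tr B(x))+b-b\,e\cdot B(x)e+O(\delta)\\
&=\kappa-(p-1)\tr B(x)+S_0+O(\sqrt\delta),
\end{align*}
where
$$
S_0=\tr\big(B(x)^{1/2}(I-b\,e\otimes e)B(y)^{1/2}\big).
$$
The function $S_0$ is bounded on all of $\R^{2N}$. Lemma \ref{posdef}, applied to the columns of $B^{1/2}$, gives $\int S_0\,d\Pi\ge0$. This proves \eqref{Slow}.

\medskip
\noindent\textit{Step 3. Choice of the parameters.}
Since $H=2E+Z/p$, we deduce from \eqref{HZ}, \eqref{Phi1} and \eqref{Slow} that
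\begin{equation}\label{large}
\Phi'\le4E_0-\frac{\kappa'-2}pZ+C(\sqrt\delta+\lambda^c)Z+C\mathcal E .
\end{equation}
Let $Z_1=8pE_0/(\kappa'-2)$. If $\delta$ and $\lambda$ are small, then $\Phi'\le-\frac{\kappa'-2}{4p}Z+C\mathcal E$ whenever $Z\ge Z_1$.

If $Z\le Z_1$, then $H\le H_1$ for a constant $H_1$. Take $L$ and $m_0$ from Lemma \ref{bdd}. By (i) and (iv), $S=\kappa+O(\delta)$ outside a set of $\Pi$-measure at most $\delta$. Hence $\Phi'\le K+C\delta\le-\delta_0/2$ if $\delta$ is small.

We fix $\delta$ first, then $L$ and $m_0$, and then $\lambda$. This determines $R$, independently of $r_0$. With these choices,
$$
\Phi'\le-cZ+C\mathcal E\qquad\text{almost everywhere on }\mathcal I .
$$

\medskip
\noindent\textit{Step 4. Integration.}
Integrate over $[t_1,t_2]\subset\mathcal I$, bound $\Phi$ by \eqref{Phi1}, and let $r_0\to0$. Dominated convergence gives
$$
\int_{t_1}^{t_2}Z\,dt\lesssim R\big(Z(t_1)^{1/2}+Z(t_2)^{1/2}\big).
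$$
If $[t_0-s_0,t_0+s_0]\subset\mathcal I$, the function $y(s)=\int_{t_0-s}^{t_0+s}Z\,dt$ therefore satisfies $y'\gtrsim1+(y/R)^2$ on $[0,s_0]$; here we also used $Z\gtrsim1$. Thus $\frac d{ds}\arctan(y/R)\gtrsim1/R$, and we conclude that
\begin{equation}\label{IR}
|\mathcal I|\lesssim R=C_0\lambda^{-1/\beta}. \qedhere
\end{equation}
\end{proof}

\section{Divergence to infinity for exceptional parameters}\label{div}

\begin{proof}[Proof of Theorem \ref{growth}]
Exceptional parameters belong to the long range case, and $k=\beta_*$ is an integer with $b\le k$. Suppose that $T^*=\infty$, and put $H_T=1+\sup_{[0,T]}H$. For small $\vartheta>0$ we repeat the proof of Proposition \ref{crit} on $\mathcal I=[0,T]$, with $\beta=k-\vartheta^2$ and $\kappa'=(p-2)(N-k+1)=p>2$.

In that proof, Lemma \ref{long} was used only to make $Z(u\mathbf 1_\Omega)/Z$ smaller than a fixed constant, see \eqref{CS}. We now achieve this with a value of $\lambda$ that depends on $H_T$.

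Write $Z_{p,b}$ to display the exponents. Put $p_0=2+\frac2{N-\beta}$ and $b_0=b-2\vartheta^2\in(0,\beta)$. Then \eqref{Zlong} applies to $Z_{p_0,b_0}$. Define $(p_1,b_1)$ by
$$
(p,b)=(1-\vartheta)(p_0,b_0)+\vartheta(p_1,b_1).
$$
As $\vartheta\to0$ we have $(p_1,b_1)\to(p,b)$. So for small $\vartheta$, the Hardy--Littlewood--Sobolev and Sobolev inequalities give $Z_{p_1,b_1}(u)\lesssim(1+H)^{p+1}$. By H\"older's inequality, for small $\vartheta$,
$$
Z(u\mathbf 1_\Omega)\le Z_{p_0,b_0}(u\mathbf 1_\Omega)^{1-\vartheta}Z_{p_1,b_1}(u)^\vartheta\lesssim\lambda^{\frac b{2k}}H_T^{p\vartheta}(1+H).
$$
We may therefore take $\lambda=c_\vartheta H_T^{-2kp\vartheta/b}$. Then \eqref{IR} reads $T\le C_\vartheta H_T^{C\vartheta}$, with $C$ independent of $\vartheta$ and $C_\vartheta$ independent of $T$. Since $\vartheta$ is arbitrarily small, the theorem follows. Negative times are treated by time reversal.
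\end{proof}

\section{The nonlinear Schr\"odinger equation}\label{secNLS}

\begin{proof}[Proof of Theorem \ref{thmNLS}]
Let $\alpha=2s_c$, so that $q=q_\alpha$. Now $Z=\|u\|_{L^q}^q$, $H=2E+\frac2qZ$, and
$$
K=2H-\frac{N(q-2)}qZ=2\kappa E-(\kappa-2)H,\qquad\kappa=\frac{N(q-2)}2 .
$$
The condition $\mathcal G>1$ is preserved by the flow \cite{AN,Gu}, so Lemma \ref{trap} and \eqref{HZ} hold as before. By the local theory \cite{Caz}, Lemma \ref{virial} holds with last term $-\frac{q-2}q\int|u|^q\dv a$.

Apply Proposition \ref{W} with $\beta=\alpha$. By (iii), $\dv a\ge N-k+1-C\delta$ on $\{\ell\ge r_0\}$, and \eqref{morrey} controls the integral over $\Omega$. With $\mathcal E=\int_{\{0<\ell<r_0\}}|u|^q$ we obtain
$$
\Phi'\le4E_0-\frac{(q-2)(N-k+1)-4}q\,Z+C(\delta+\lambda^c)Z+C\mathcal E .
$$
Here $(q-2)(N-k+1)>(q-2)(N-\alpha)=4$, so this replaces \eqref{large}. When $Z$ is bounded, (iv) and \eqref{cubes} with $s=q$ give $\Phi'\le K+C\delta$ for small $m_0$. Steps 3 and 4 of the proof of Proposition \ref{crit} then apply unchanged.
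\end{proof}

\appendix
\section{The weight for $\beta=1$}\label{app}

The construction below is due to Yang \cite{Y}; its $H^1$ version is in \cite{LY}. We add a mollification and check the properties listed in Proposition \ref{W}.

Fix a coordinate $x_i$ and an even mollifier $\varphi\ge0$ supported in $[-r_0,r_0]$. Integrate $\rho$ and $j_i$ over the other coordinates and convolve with $\varphi$; call the results $\sigma(s)$ and $\iota(s)$. Let $P(s)=\int_{-\infty}^s\sigma$. Then $\partial_tP=-2\iota\in C_tL^2(\R)$, and $\int\sigma'^2/\sigma\le4H$ by the Cauchy--Schwarz inequality. Define
$$
\sigma^*(s)=\sup_{r>0,\,\pm}\ \frac2{r^2}\int_0^r(r-v)\,\sigma(s\pm v)\,dv\ \ge\ \sigma(s).
$$
This function is Lipschitz and tends to zero at infinity.

For $\Lambda>0$ let $w'=P-\Lambda s$, let $\widehat w$ be the least concave majorant of $w$, and put $D=\widehat w-w\ge0$. We have $D(s)=0$ exactly when the tangent to $w$ at $s$ lies above $w$. By Taylor's formula this means $\sigma^*(s)\le\Lambda$. On each component of the bounded open set $\{\sigma^*>\Lambda\}$, $\widehat w$ is affine and is tangent to $w$ at the endpoints. Hence $F_\Lambda=P+D'$ is Lipschitz, $0\le F_\Lambda\le1$, and almost everywhere
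$$
F_\Lambda'=\Lambda\ \text{ on }\{\sigma^*>\Lambda\},\qquad F_\Lambda'=\sigma\le\Lambda\ \text{ elsewhere}.
$$
In particular $D(\Lambda-F_\Lambda')=0$. Let the subscripts $1,2$ refer to two times, with the same $\Lambda$. Integration by parts gives
$$
\int(F_1-F_2)(D_1'-D_2')=-\int\big(D_1(\Lambda-F_2')+D_2(\Lambda-F_1')\big)\le0,
$$
that is,
\begin{equation}\label{mono}
\|F_1-F_2\|_{L^2}^2\le\int(F_1-F_2)(P_1-P_2).
\end{equation}

Put $\Lambda_1=\lambda/16$ and $\Lambda_0=e^{-\mathcal L}\Lambda_1$ with $\mathcal L\ge1$, and define
$$
\phi=\frac1{\mathcal L}\int_{\Lambda_0}^{\Lambda_1}\frac{F_\Lambda}\Lambda\,\frac{d\Lambda}\Lambda,\qquad a_i(x)=(\varphi\ast\phi)(x_i),\qquad A=\nabla a .
$$
Then $0\le\phi\le1/\Lambda_0$ and $0\le\phi'\le1$, which gives (i) with $C_0=16\sqrt N e^{\mathcal L}$. By \eqref{mono}, $t\mapsto\phi(t)-\phi(t_0)$ is locally Lipschitz in $L^2(\R)$, and
$$
\int\partial_ta_i\,j_i\,dx=\int\partial_t\phi\ \iota\,ds=-\frac12\int\partial_t\phi\ \partial_tP\,ds\le0
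$$
for almost every $t$.

With $\bar\sigma=\min\{\Lambda_1,\max\{\sigma^*,\Lambda_0\}\}$ we have $\mathcal L\phi'=\log(\bar\sigma/\Lambda_0)+\sigma(\bar\sigma^{-1}-\Lambda_1^{-1})$. Therefore
$$
\mathcal L|\phi''|\le\frac{|(\sigma^*)'|+|\sigma'|}{\sigma^*}\le2\nu_1,\qquad\nu_1(s)=\sup_{\mathcal J\ni s}\frac{\int_{\mathcal J}|\sigma'|}{\int_{\mathcal J}\sigma},
$$
where $\mathcal J$ ranges over closed intervals. The second inequality holds because each average $V$ in the definition of $\sigma^*$ satisfies $|V'|\le\nu_1V$ and $|V''|\le\|\sigma''\|_{L^\infty}$. On the line, the uncentered maximal operator of any measure is bounded on $L^2$ with an absolute constant. Hence
$$
\Big|\int\partial_i^2a_i\,\partial_i\rho\,dx\Big|=\Big|\int\phi''\sigma'\,ds\Big|\lesssim\frac1{\mathcal L}\int\frac{\sigma'^2}\sigma\,ds\lesssim\frac H{\mathcal L}.
$$
Summing over $i$ and taking $\mathcal L=C/\delta$ gives (ii).

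Finally, let $r\ge r_0$ and $m(x,r)\ge\lambda r$. Then $\sigma$ has mass at least $\lambda r$ on $[x_i-2r,x_i+2r]$. For $s$ in this interval, one of the two averages of length $8r$ is at least $\lambda/16$. So $\phi'=1$ on the interval, and $A=I$ on $B(x,r)$. This proves (iii), and also (iv) since $\lambda L\le m_0$. \qed

\begin{thebibliography}{99}

\bibitem{AN} T. Akahori and H. Nawa, \emph{Blowup and scattering problems for the nonlinear Schr\"odinger equations}, Kyoto J. Math. 53 (2013), 629--672.

\bibitem{AR} A. K. Arora and S. Roudenko, \emph{Global behavior of solutions to the focusing generalized Hartree equation}, arXiv:1904.05339 (2019).

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.

\bibitem{BS} R. Bai and T. Saanouni, \emph{Finite time blow-up of non-radial solutions for some inhomogeneous Schr\"odinger equations}, arXiv:2306.15210 (2023).

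\bibitem{CG} D. Cao and Q. Guo, \emph{Divergent solutions to the 5D Hartree equations}, arXiv:1101.2053 (2011).

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.

\bibitem{DM} B. Dodson and J. Murphy, \emph{A new proof of scattering below the ground state for the non-radial focusing NLS}, Math. Res. Lett. 25 (2018), 1805--1825.

\bibitem{DWZ} D. Du, Y. Wu and K. Zhang, \emph{On blow-up criterion for the nonlinear Schr\"odinger equation}, Discrete Contin. Dyn. Syst. 36 (2016), 3639--3650.

\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977), 1794--1797.

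\bibitem{Gu} C. D. Guevara, \emph{Global behavior of finite energy solutions to the $d$-dimensional focusing nonlinear Schr\"odinger equation}, Appl. Math. Res. Express (2014), 177--243.

\bibitem{He} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{HR} J. Holmer and S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3D NLS equation}, Comm. Partial Differential Equations 35 (2010), 878--905.

\bibitem{LY} B. Liu and B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554 (2026).

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991), 317--330.

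\bibitem{Y} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675 (2026).

\end{thebibliography}

\end{document}
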